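\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{xcolor}
\usepackage[colorlinks,linkcolor=teal,citecolor=teal]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\MV}{\mathcal{V}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The converse of the Andreotti--Grauert theorem]{Convexity versus global solvability: the converse of the Andreotti--Grauert theorem}
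\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs $(n,q)$ for which the vanishing of coherent cohomology in degrees $\geq q$ forces a complex $n$-manifold to carry a $q$-convex exhaustion function. This happens exactly when $q=1$ or $q\geq n$, and the converse of the Andreotti--Grauert finiteness theorem holds for exactly the same pairs. The counterexamples are built from twistor spaces of flat $4$-manifolds whose fundamental groups have no nontrivial finite-dimensional representations. We also prove that the complement of the Veronese surface in $\PP^4$, which is not $2$-complete, is cohomologically $2$-complete, and that the gap between the two notions is unbounded for Zariski open subsets of Euclidean spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{AG62}, A. Andreotti and H. Grauert extended Cartan's Theorem B to complex manifolds that are only partially convex. A smooth real function on an $n$-dimensional complex manifold $X$ is \emph{$q$-convex} at a point if its Levi form there has at least $n-q+1$ positive eigenvalues. The manifold is \emph{$q$-complete} if it has a smooth exhaustion function that is $q$-convex everywhere, and \emph{$q$-convex} if it has one that is $q$-convex outside a compact set. It is \emph{cohomologically $q$-complete} if
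\begin{align*}
H^i(X,\cF)=0\quad\text{for all $i\geq q$ and all coherent analytic sheaves $\cF$ on $X$,}
\end{align*}
and \emph{cohomologically $q$-convex} if all these groups are finite-dimensional. The theorem of Andreotti and Grauert reads
\begin{align}
q\text{-complete}\ &\Longrightarrow\ \text{cohomologically $q$-complete},\label{ag1}\\
q\text{-convex}\ &\Longrightarrow\ \text{cohomologically $q$-convex}.\label{ag2}
\end{align}
Whether these implications can be reversed is a basic problem of the theory, often called the Andreotti--Grauert conjecture (see the survey \cite{Co97}). The converse of (\ref{ag1}) is known in three classical cases: (i) $q=1$, by Serre's criterion for Stein manifolds; (ii) $q\geq n$, by \cite{GW75}; (iii) $X$ is a domain with $C^2$ boundary in a Stein manifold, by \cite{EV80}.

Q. Ji and J. Yao \cite{JY25} recently placed the vanishing theorem and Morse theory in a common framework. They defined $q$-convex functions with respect to any Levi flat structure $\MV$, and proved that a $q$-convex exhaustion makes the Treves complex globally solvable in degrees $\geq q$, with coefficients in any basic vector bundle. In \cite{JY26} they showed that convexity of the individual leaves is not enough. It is natural to ask whether their hypothesis is necessary.

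At the real end of this framework, $\MV=\C TM$, it is not necessary, for two familiar reasons. A Morse function detects torsion in homology, and it detects the whole fundamental group. Cohomology with coefficients in flat complex vector bundles of finite rank can miss both. We will show that both phenomena survive at the complex end. The difficulty is that a complex manifold has far more coherent sheaves than flat bundles. These sheaves need not have any sections, nor extend across the boundary, and the vanishing must be proved for all of them.

Our main result uses the fundamental group.

\begin{thm}\label{t1}
Let $2\leq q\leq n-1$. There exist connected, cohomologically $q$-complete complex manifolds $Y$ and $Y'$ of dimension $n$ such that
\begin{enumerate}
\item[$(i)$] $Y$ is $q$-convex but not $q$-complete;
\item[$(ii)$] $Y'$ is not $q$-convex.
\end{enumerate}
\end{thm}

Together with the classical cases, this settles both converse problems for manifolds in every dimension and degree.

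\begin{cor}\label{c1}
For positive integers $n$ and $q$, the following are equivalent.
\begin{enumerate}
\item[$(i)$] Every connected cohomologically $q$-complete $n$-manifold is $q$-complete.
\item[$(ii)$] Every connected cohomologically $q$-convex $n$-manifold is $q$-convex.
\item[$(iii)$] $q=1$ or $q\geq n$.
\end{enumerate}
\end{cor}

The essential case of Theorem \ref{t1} is $(n,q)=(3,2)$. There $Y$ and $Y'$ are twistor spaces of open $4$-manifolds immersed in $\R^4$, and so they are unramified domains over $\PP^3$. The sections of the dual of any coherent sheaf along the twistor lines form a local system of finite rank on the $4$-manifold. We choose the fundamental group so that every such local system is trivial. This gives a Hartogs theorem, and duality turns it into the vanishing of $H^2$. The fundamental group itself then obstructs convexity (Section \ref{twistor}).

Torsion gives counterexamples that are algebraic and simply connected. Regard $\PP^4$ as the space of binary quartics, and let $V\subseteq\PP^4$ be the set of perfect squares. This is the Veronese surface, projected isomorphically into $\PP^4$.

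\begin{thm}\label{t2}
The manifold $\PP^4\setminus V$ is cohomologically $2$-complete but not $2$-complete. More generally, for $2\leq q\leq n-2$ there is a simply connected quasi-projective $n$-manifold that is cohomologically $q$-complete but not $q$-complete.
\end{thm}

In Section \ref{veronese} we identify $H^2$ with the obstruction to a system of six Cousin problems. After a division by $2$, the system can be solved approximately by Runge's theorem in one variable, and the finiteness theorem makes the solution exact.

The last result concerns domains in $\C^n$. It shows that the regularity of the boundary cannot be dropped in \cite{EV80}.

\begin{thm}\label{t3}
$(i)$ For $3\leq q\leq n-3$, there is a finite union of coordinate subspaces of $\C^n$ whose complement is cohomologically $q$-complete but not $q$-complete.

$(ii)$ For every $k\geq1$, there is such a complement in $\C^{6k}$ that is cohomologically $(2k+1)$-complete but not $3k$-complete.
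\end{thm}

In the language of \cite{JY25}, we obtain the following.

\begin{cor}\label{c2}
For $2\leq q\leq n-1$, there is a manifold with a complex structure $\MV$ of rank $n$ for which the conclusion of \cite[Theorem 1.1]{JY25} holds, for every basic vector bundle $E$ and every admissible twisting form $\vartheta$, although no exhaustion function is $q$-convex with respect to $\MV$.
\end{cor}

\begin{remark}
$(i)$ Y. Alaoui \cite{Al22} has claimed counterexamples with $q=n-1$ among domains in $\C^n$. The background is the work of Diederich--Forn\ae ss \cite{DF85} and Matsumoto \cite{Ma02} on $q$-convexity with corners. We have not verified that claim and do not use it. To our knowledge, neither Corollary \ref{c1} nor the vanishing in Theorem \ref{t2} has been proved before.

$(ii)$ The use of torsion as an obstruction is not new. It is classical that $\PP^4\setminus V$ is $2$-convex and not $2$-complete (see \cite{Ba70} and \cite{Co97}), and the vanishing for \emph{algebraic} coherent sheaves on it follows from the work of Ogus \cite{Og73}. Ottem \cite{Ot12} used torsion to construct $q$-ample line bundles that are not $q$-positive. What Theorem \ref{t2} adds is the vanishing for all analytic coherent sheaves.

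$(iii)$ The arrangement behind Theorem \ref{t3} is Reisner's \cite{Re76}. The algebraic and \'etale cohomological dimensions of its complement are given by the results of Lyubeznik \cite{Ly84} and Yan \cite{Ya00}. Our proof transfers a known cellular resolution of its ideal (see \cite{MS05}) to constant sheaves.
\end{remark}

\section{Preliminaries}

In this section we recall the facts on coherent cohomology that we need and record two obstructions to convexity. We then show how one counterexample produces others of higher degree and dimension. Manifolds are Hausdorff and second countable, and $\cL\varphi$ denotes the Levi form of $\varphi$.

\subsection{Coherent cohomology and duality}

Let $\cF$ be a coherent sheaf on an $n$-dimensional complex manifold $X$. The \v Cech complex of a countable Stein covering consists of Fr\'echet spaces, and it gives $H^p(X,\cF)$ its usual topology. A continuous linear map of Fr\'echet spaces whose range has finite codimension has closed range. In particular, $H^p(X,\cF)$ is Hausdorff when it is finite-dimensional.

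Every $n$-manifold is $(n+1)$-complete. Greene and Wu \cite{GW75} proved that a connected noncompact $n$-manifold is $n$-complete. By (\ref{ag1}), such a manifold satisfies
\begin{align}\label{top}
H^i(X,\cF)=0,\quad i\geq n.
\end{align}

Let $K_X$ be the canonical sheaf. For a closed set $S\subseteq X$, we write $\Ext^i_S(X,\cF)$ for the global group $\Ext^i_{\cO_X}(\cF,K_X)$ with supports in $S$. We omit $S$ when $S=X$, and we write $\Ext_c^i(X,\cF)$ for the direct limit over compact $S$. These groups satisfy excision. For closed sets $S\subseteq S'$ there is a long exact sequence
\begin{align}\label{les}
\cdots\to\Ext^i_S(X,\cF)\to\Ext^i_{S'}(X,\cF)\to\Ext^i_{S'\setminus S}(X\setminus S,\cF)\to\Ext^{i+1}_S(X,\cF)\to\cdots.
\end{align}

\begin{thm}[\cite{RR70}; see also {\cite[Chapter VII]{BS76}}]\label{duality}
The Yoneda product and the trace define a surjection of $\Ext_c^{n-p}(X,\cF)$ onto the continuous dual of $H^p(X,\cF)$, compatible with inclusions of open sets. It is bijective if $H^{p+1}(X,\cF)$ is Hausdorff.
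\end{thm}

We also use the standard exhaustion lemma of \cite{AG62}.

\begin{lemma}\label{ml}
Let $X$ be the union of open sets $X_1\subseteq X_2\subseteq\cdots$, and let $p\geq1$. Suppose that, for every $j$, we have $H^p(X_j,\cF)=0$ and the restriction $H^{p-1}(X_{j+1},\cF)\to H^{p-1}(X_j,\cF)$ has dense range. Then $H^p(X,\cF)=0$.
\end{lemma}

\begin{proof}
Let $\mathfrak U$ be a countable basis of relatively compact Stein open subsets of $X$, and let $\mathfrak U_j$ consist of those contained in $X_j$. Cochains on $\mathfrak U_j$ extend by zero to $\mathfrak U_{j+1}$, so coboundaries extend to coboundaries. Hence the restriction of $(p-1)$-cocycles has dense range.

Given a $p$-cocycle on $\mathfrak U$, let $P_j$ be the set of its primitives on $\mathfrak U_j$. Each $P_j$ is a nonempty complete metric space, and the maps $P_{j+1}\to P_j$ are continuous with dense range. By the abstract Mittag-Leffler theorem, $\varprojlim P_j\neq\emptyset$. Any element of this limit is a primitive on $\mathfrak U$.
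\end{proof}

\subsection{Convexity and Morse theory}

For a complex structure, a function $\varphi$ is $q$-convex in the sense of \cite{JY25} if $\cL\varphi$ has at most $q-1$ nonpositive eigenvalues on $\Ker\partial\varphi$. For exhaustion functions, this leads to the same class of manifolds as Grauert's condition.

\begin{lemma}\label{chi}
Let $\varphi$ be a smooth exhaustion function. Suppose that $\cL\varphi$ has at most $q-1$ nonpositive eigenvalues on $\Ker\partial\varphi$ at each point of $\{\varphi\geq c\}$. Then $\chi(\varphi)$ is $q$-convex on $\{\varphi\geq c\}$ for a suitable convex, strictly increasing function $\chi$.
\end{lemma}

\begin{proof}
At each point of $\{\varphi\geq c\}$, the form $\cL\varphi+C|\partial\varphi|^2$ is positive definite on a subspace of codimension at most $q-1$ once $C$ is large. By compactness, one $C$ serves on all of $\{c\leq\varphi\leq c'\}$, for any given $c'$. Since $\cL\chi(\varphi)=\chi'\cL\varphi+\chi''|\partial\varphi|^2$, it suffices to make $\chi''/\chi'$ large enough on each interval.
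\end{proof}

\begin{lemma}\label{morse}
Let $X$ be a complex manifold of dimension $n$.
\begin{enumerate}
\item[$(i)$] If $X$ is $q$-complete, it has the homotopy type of a CW complex of dimension at most $n+q-1$.
\item[$(ii)$] If $X$ is $(n-1)$-convex, there is a compact set $S$ such that every loop in $X\setminus S$ can be freely homotoped out of any given compact subset of $X$. If $X$ is $(n-1)$-complete, one can take $S=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=n-1$ in case $(ii)$. After a small perturbation in the strong $C^2$ topology, the exhaustion $\varphi$ is a Morse function that is $q$-convex on $\{\varphi\geq c\}$, for some regular value $c$. In the complete case we take $c<\min\varphi$.

A real subspace of dimension $n+q$ in $\C^n$ contains a complex subspace of dimension $q$. If the real Hessian at a critical point were negative definite on the former, the Levi form would be negative definite on the latter. So every critical point in $\{\varphi\geq c\}$ has index at most $n+q-1$, and $(i)$ follows from \cite{Mi63}.

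In case $(ii)$, these critical points have index at least $2$ for $-\varphi$. For any regular value $c'>c$, the set $\{\varphi\geq c\}$ is therefore obtained, up to homotopy, by attaching cells of dimension at least $2$ to $\{\varphi\geq c'\}$. Take $S=\{\varphi\leq c\}$ and use cellular approximation.
\end{proof}

The restriction of a $q$-convex function to a complex submanifold is $q$-convex. Thus a closed complex submanifold of a $q$-complete manifold is $q$-complete.

\subsection{Raising the degree and the dimension}

\begin{lemma}\label{proj}
If $X$ is cohomologically $q$-complete, then $X\times\PP^k$ is cohomologically $(q+k)$-complete. If $X$ is $q$-convex, then $X\times\PP^k$ is $(q+k)$-convex.
\end{lemma}

\begin{proof}
The direct images on $X$ of a coherent sheaf on $X\times\PP^k$ are coherent, and they vanish in degrees greater than $k$. The Leray spectral sequence gives the first assertion. For the second, pull back the exhaustion function.
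\end{proof}

\begin{prop}\label{raise}
Let $q\geq2$, and let $X$ be a connected $m$-dimensional manifold that is $q$-convex and cohomologically $q$-complete, but not $q$-complete. Suppose that there is a holomorphic immersion $f:X\to\PP^N$. Then for every $l\geq1$:
\begin{enumerate}
\item[$(i)$] the total space $E$ of $f^*\cO(-1)^{\oplus l}$ is $q$-convex and cohomologically $q$-complete, but not $q$-complete;
\item[$(ii)$] there is a connected, cohomologically $q$-complete manifold of dimension $m+l$ that is not $q$-convex.
\end{enumerate}
\end{prop}

\begin{proof}
A point of $E$ consists of a point $x\in X$ and $l$ vectors on the line $f(x)\subseteq\C^{N+1}$. These vectors define a holomorphic map $v:E\to\C^r$, where $r=l(N+1)$. The map $v$ is an immersion off the zero section, and its components generate the ideal sheaf of the zero section. Put $E^1=\{|v|<1\}$, and let $D$ be either $E$ or $E^1$.

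\emph{Step 1. $D$ is $q$-convex.} Let $\varphi$ be an exhaustion of $X$ that is $q$-convex outside a compact set $S$. Put $\psi=|v|^2$ and $\gamma=1$ if $D=E$. Put $\psi=-\log(1-|v|^2)$ and $\gamma=(1-|v|^2)^{-1}$ if $D=E^1$. Then $\varphi+\psi$ exhausts $D$. The form $\cL\psi\geq\gamma\cL|v|^2$ is semipositive, and it is positive on the fibres.

Over $X\setminus S$, take a subspace of codimension at most $q-1$ on which $\cL\varphi>0$. The form $\cL(\varphi+\psi)$ is positive definite on its preimage in the tangent space of $D$.

In a local trivialization, $|v|^2=|\tilde f(x)|^2|t|^2$, where $\tilde f$ is a lift of $f$ and $t\in\C^l$. Hence, for $v\neq0$,
\begin{align*}
\cL\psi\geq\gamma|v|^2\cL\log|v|^2\geq\gamma|v|^2\cL\log|\tilde f|^2.
\end{align*}
The form $\cL\log|\tilde f|^2$ is the pullback of the Fubini--Study metric, so it is positive definite on $X$. Also $\gamma|v|^2\to\infty$ as $\psi\to\infty$. Over $S$ we therefore have $\cL(\varphi+\psi)\geq\frac12\cL\psi>0$ once $\psi$ is large.

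\emph{Step 2. $D$ is cohomologically $q$-complete.} We use descending induction on $i\geq q$. Suppose that $H^{i+1}(D,\cdot)$ vanishes on coherent sheaves, so that $H^i(D,\cdot)$ is right exact. By Step 1 and (\ref{ag2}), $H:=H^i(D,\cF)$ is a finite-dimensional module over $\C[v_1,\dots,v_r]$. Let $\mathfrak m_a$ be the maximal ideal of a point $a\in\C^r$. Right exactness, applied to $\cF^{\oplus r}\to\cF\to\cF/\mathfrak m_a\cF\to0$, gives
\begin{align*}
H/\mathfrak m_aH\cong H^i(D,\cF/\mathfrak m_a\cF).
\end{align*}
The sheaf $\cF/\mathfrak m_a\cF$ has discrete support if $a\neq0$, and it is a coherent sheaf on $X$ if $a=0$. So $H/\mathfrak m_aH=0$ for all $a$, and Nakayama's lemma gives $H=0$.

The zero section is a closed copy of $X$ in $E$, so $E$ is not $q$-complete. This proves $(i)$.

\emph{Step 3. Gluing copies of $E^1$.} Choose distinct points $p_\pm\in E$ with $|v(p_\pm)|=1$. Choose holomorphic charts $z^\pm$ centred at them, with disjoint domains that miss the zero section, each onto the ball of radius $2$. We may take $z_1^\pm$ to be a positive multiple of $\langle v,v(p_\pm)\rangle-1$. Then
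\begin{align}\label{half}
\re z_1^\pm<0\quad\text{at all points of $E^1$ in the chart.}
\end{align}
Let $B_\pm=\{|z^\pm|<1\}$. The sets $B_\pm\cap E^1$ are Stein, since $|v|^2$ is plurisubharmonic.

Take copies of the open set $E^1\cup B_+\cup B_-\subseteq E$, indexed by $j\in\Z$. Identify $B_+$ in the $j$-th copy with $B_-$ in the next copy by $z^-=-z^+$. The quotient $Y'$ is Hausdorff. Indeed, two inseparable points would have coordinates $z^+$ and $z^-=-z^+$ on the unit sphere and would both lie in $E^1$, contrary to (\ref{half}). Thus $Y'$ is a connected complex manifold.

By (\ref{half}), the copies of $E^1$ are disjoint in $Y'$. Let $W$ be their union and $W'$ the union of the balls. Both $W'$ and $W\cap W'$ are Stein. Since $q\geq2$, Step 2 and the Mayer--Vietoris sequence show that $Y'$ is cohomologically $q$-complete.

The zero sections are closed in $Y'$, and a compact set meets only finitely many of them. If $Y'$ were $q$-convex, its exhaustion would restrict to a $q$-convex exhaustion of one of these copies of $X$. This is impossible, and $(ii)$ follows.
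\end{proof}

\section{Twistor spaces and the fundamental group}\label{twistor}

This section proves a Hartogs theorem for coherent sheaves on flat twistor spaces, and deduces Theorem \ref{t1} and its corollaries.

\subsection{Continuation along twistor lines}

We identify $\R^4$ with the set of matrices
\begin{align*}
x=\begin{pmatrix}u&-\bar v\\ v&\bar u\end{pmatrix},\quad u,v\in\C.
\end{align*}
The map $(x,[\xi])\mapsto[\xi:x\xi]$ is a diffeomorphism of $\R^4\times\PP^1$ onto the complement of a line in $\PP^3$. This is the flat twistor space (see \cite{AHS78}).

Let $M$ be a $4$-manifold with an immersion $\iota:M\to\R^4$. We pull back the complex structure to $Z:=M\times\PP^1$, which then has a locally biholomorphic map to $\PP^3$. Let $\pi:Z\to M$ be the projection, and put $Z_U=\pi^{-1}(U)$ for $U\subseteq M$.

The next lemma is well known (see \cite{Le84}). We include the computation.

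\begin{lemma}\label{levi}
Let $\rho$ be a smooth real function on $M$. Wherever $d\rho\neq0$, the Levi form of $\rho\circ\pi$ has one positive and one negative eigenvalue on $\Ker\partial(\rho\circ\pi)$.
\end{lemma}

\begin{proof}
For $a,b\in{\rm SU}(2)$ and $x_0\in\R^4$, the map $(x,[\xi])\mapsto(axb^{-1}+x_0,[b\xi])$ is induced by a projective transformation. We may therefore work at $x=0$, $[\xi]=[1:0]$, and, after rescaling $\rho$, assume that $\rho=\rho(0)+2\re u+O(|x|^2)$.

With $[\xi]=[1:\zeta]$, holomorphic coordinates are $\zeta$, $w_1=u-\bar v\zeta$ and $w_2=v+\bar u\zeta$. Solving for $u$ and $v$ gives
\begin{align*}
u=\frac{w_1+\zeta\bar w_2}{1+|\zeta|^2},\qquad v=\frac{w_2-\zeta\bar w_1}{1+|\zeta|^2}.
\end{align*}
Up to terms of third order, $\rho\circ\pi$ equals $\rho(0)+2\re(w_1+\zeta\bar w_2)+Q(w_1,w_2)$, where $Q$ is a real quadratic form. On $\{w_1=0\}$ the Levi form is $2\re(\zeta\bar w_2)+c|w_2|^2$ for some $c\in\R$, and its determinant is $-1$.
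\end{proof}

\begin{lemma}\label{local}
Let $U\subseteq M$ be open, let $\cG$ be a coherent sheaf on $Z_U$, and put $\cE=\mathcal{H}om(\cG,K_Z)$. Then $\pi_*\cE$ is a locally constant sheaf of finite-dimensional vector spaces on $U$.
\end{lemma}

\begin{proof}
Dualizing a local presentation of $\cG$ exhibits $\cE$ locally as the kernel of a morphism $\cO^a\to\cO^b$. Two properties of holomorphic functions therefore pass to sections of $\cE$. The first is the identity theorem. The second is E. E. Levi's theorem: a section on a domain extends across any smooth boundary point at which the Levi form has a negative eigenvalue.

Let $B\subseteq U$ be an open set that $\iota$ maps diffeomorphically onto a round ball, and let $B_0\Subset B$ be any smaller ball. Interpolating centres and radii linearly gives balls $B_t$, $0\leq t\leq1$, with $B_1=B$ and $B_t\Subset B_{t'}$ for $t<t'$.

Let $t<1$, and consider a section of $\cE$ on $Z_{B_t}$. By Lemma \ref{levi}, it extends to a neighbourhood of each boundary point. In a collar of the boundary, we choose these neighbourhoods of the form $O\times(-\epsilon,\epsilon)$, with $O$ open in the boundary. Each component of the intersection of two of them meets $Z_{B_t}$, so the extensions agree. The boundary is compact, and hence the section extends to $Z_{B_{t'}}$ for some $t'>t$. Passing to the supremum of such $t'$, we conclude that the restriction
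\begin{align}\label{res}
\cE(Z_B)\longrightarrow\cE(Z_{B_0})
\end{align}
is bijective. Since $B_0$ was arbitrary, $\pi_*\cE$ is constant on $B$.

Finally, (\ref{res}) is an isomorphism of Fr\'echet spaces, and it is compact by Montel's theorem. So these spaces are finite-dimensional.
\end{proof}

\begin{prop}\label{hartogs}
Let $U'\subseteq U$ be nonempty connected open subsets of $M$. Suppose that every finite-dimensional complex representation of $\pi_1(U)$ is trivial. Then for every coherent sheaf $\cF$ on $Z_U$,
\begin{align*}
\Ext^1_{Z_U\setminus Z_{U'}}(Z_U,\cF)=0.
\end{align*}
\end{prop}

\begin{proof}
The local systems of Lemma \ref{local} are constant on $U$. Hence, for every coherent sheaf $\cG$ on $Z_U$, each morphism $\cG\to K_Z$ defined over $Z_{U'}$ extends to $Z_U$. In particular, $\Ext^0(Z_U,\cF)\to\Ext^0(Z_{U'},\cF)$ is surjective. By (\ref{les}), it remains to show that $\Ext^1(Z_U,\cF)\to\Ext^1(Z_{U'},\cF)$ is injective.

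An element of the kernel is represented by an extension
\begin{align*}
0\longrightarrow K_Z\stackrel{\alpha}{\longrightarrow}\cG\longrightarrow\cF\longrightarrow0
\end{align*}
on $Z_U$ that has a retraction $\beta:\cG\to K_Z$ over $Z_{U'}$. The sheaf $\cG$ is coherent, so $\beta$ extends to $Z_U$. The holomorphic function $\beta\circ\alpha$ equals $1$ on $Z_{U'}$, and therefore on $Z_U$. Thus the extension splits.
\end{proof}

\subsection{The three-dimensional examples}

Higman \cite{Hi51} proved that the group
\begin{align*}
\Gamma=\langle g_i,\ i\in\Z/4\mid g_i^{-1}g_{i+1}g_i=g_{i+1}^2\rangle
\end{align*}
is infinite and has no nontrivial finite quotient. Finitely generated linear groups are residually finite \cite{Ma40}. So every finite-dimensional representation of $\Gamma$ is trivial, and the same holds for any free product of copies of $\Gamma$.

Embed a finite $2$-complex with fundamental group $\Gamma$ in $\R^5$, and let $N$ be the boundary of a smooth regular neighbourhood. The complex has codimension $3$, so $\pi_1(N)=\Gamma$. Joining successive translates of $N$ by tubes, we obtain an infinite connected sum
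\begin{align*}
M=N_1\#N_2\#N_3\#\cdots
\end{align*}
as a two-sided hypersurface in $\R^5$. Its tangent bundle is stably trivial. Since $M$ is an open $4$-manifold, it has the homotopy type of a $3$-complex, so $TM$ is trivial. By Hirsch's theorem \cite{Hi61}, an open parallelizable $4$-manifold immerses in $\R^4$. We fix such an immersion and form the twistor space $Z$ of $M$.

Put $I_j=(j-\frac14,j+\frac14)$. Choose a smooth exhaustion function $\rho$ on $M$ such that, for each $j\geq1$, the set $\rho^{-1}(I_j)\cong S^3\times I_j$ is the neck between $N_j$ and $N_{j+1}$, on which $\rho$ is the second projection. For $t<t'$ in $\bigcup_jI_j$, the sets
\begin{align*}
\{\rho<t\},\quad\{t<\rho<t'\},\quad\{\rho>t\}
\end{align*}
are connected. Their fundamental groups are free products of copies of $\Gamma$, possibly with no factors. Put $Z_j=\pi^{-1}\{\rho<j\}$ and $S_t=\pi^{-1}\{\rho\leq t\}$.

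\begin{thm}\label{three}
The manifolds $Z_j$ are $2$-convex. Both $Z_j$ and $Z$ are cohomologically $2$-complete.
\end{thm}

\begin{proof}
The function $(j-\rho\circ\pi)^{-1}$ exhausts $Z_j$ and has no critical points outside a compact set. Lemmas \ref{levi} and \ref{chi} show that $Z_j$ is $2$-convex. In view of (\ref{top}), only $H^2$ has to be considered.

Let $\cF$ be coherent on $Z_j$. Proposition \ref{hartogs}, with $U=\{\rho<j\}$ and $U'=\{t<\rho<j\}$, gives
\begin{align*}
\Ext_c^1(Z_j,\cF)=\varinjlim_{t\uparrow j}\Ext^1_{S_t}(Z_j,\cF)=0.
\end{align*}
By Theorem \ref{duality}, $H^2(Z_j,\cF)$ has no nonzero continuous linear functional. By (\ref{ag2}), it is finite-dimensional and Hausdorff. Hence $H^2(Z_j,\cF)=0$.

Now let $\cF$ be coherent on $Z$. For $t\in I_j$ and $t'\in I_{j+1}$, we have the exact sequence
\begin{align*}
\Ext^1_{S_{t'}\setminus S_t}(Z\setminus S_t,\cF)\longrightarrow\Ext^2_{S_t}(Z,\cF)\longrightarrow\Ext^2_{S_{t'}}(Z,\cF).
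\end{align*}
Its first term vanishes by Proposition \ref{hartogs}, with $U=\{\rho>t\}$ and $U'=\{\rho>t'\}$. Letting $t\uparrow j$ and $t'\uparrow j+1$, and using excision, we find that
\begin{align}\label{inj}
\Ext^2_c(Z_j,\cF)\longrightarrow\Ext^2_c(Z_{j+1},\cF)
\end{align}
is injective. The groups $H^2(Z_j,\cF)$ and $H^2(Z_{j+1},\cF)$ vanish. So Theorem \ref{duality} identifies (\ref{inj}) with the transpose of the restriction $H^1(Z_{j+1},\cF)\to H^1(Z_j,\cF)$. By the Hahn--Banach theorem, this restriction has dense range. Lemma \ref{ml} now gives $H^2(Z,\cF)=0$.
\end{proof}

\subsection{All dimensions and degrees}

\begin{proof}[Proof of Theorem \ref{t1}]
First let $n=q+1$, and put
\begin{align*}
Y=Z_1\times\PP^{q-2},\qquad Y'=Z\times\PP^{q-2}.
\end{align*}
By Theorem \ref{three} and Lemma \ref{proj}, both manifolds are cohomologically $q$-complete, and $Y$ is $q$-convex.

We have $\pi_1(Y)=\Gamma\neq1$. On the other hand, the part of $Y$ over $\{t<\rho<1\}$ is simply connected and has compact complement when $t$ is close to $1$. An essential loop cannot be moved into this part. By Lemma \ref{morse} $(ii)$, $Y$ is not $q$-complete.

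Let $S\subseteq Y'$ be compact. For large $j$, there is a loop in $Y'\setminus S$ representing a nontrivial element of the $j$-th factor of $\pi_1(Y')=\Gamma*\Gamma*\cdots$. The retraction of $\pi_1(Y')$ onto this factor kills all loops over $\{\rho>j\}$. So our loop is not freely homotopic to any of them. By Lemma \ref{morse} $(ii)$, $Y'$ is not $q$-convex.

Finally, $Z_1\times\PP^{q-2}$ immerses in $\PP^3\times\PP^{q-2}$, and hence in a projective space. Proposition \ref{raise}, with $l=n-q-1$, supplies both examples when $n>q+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
If $(iii)$ fails, Theorem \ref{t1} contradicts both $(i)$ and $(ii)$. For $q=1$, assertion $(i)$ is Serre's criterion, and $(ii)$ is Narasimhan's characterization of $1$-convex spaces \cite{Na62}. For $q>n$, every manifold is $q$-complete. For $q=n$, a connected noncompact manifold is $n$-complete by \cite{GW75}. A compact one is $n$-convex, and it is not cohomologically $n$-complete because $H^n(X,K_X)\neq0$.
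\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Take $\MV=T^{0,1}Y$, with $Y$ as in Theorem \ref{t1}. Basic vector bundles are holomorphic vector bundles, and the condition imposed on $\vartheta$ in \cite{JY25} is $\bar\partial\vartheta^{0,1}=0$. The operator $\bar\partial-\vartheta^{0,1}\wedge$ then defines a holomorphic structure on the smooth bundle $K_Y\otimes E$. The complex of \cite{JY25} is the $L^2_{loc}$ Dolbeault complex of this structure, so it is globally exact in degrees $\geq q$. By Lemma \ref{chi}, an exhaustion that is $q$-convex with respect to $\MV$ would make $Y$ $q$-complete.
\end{proof}

\section{The complement of the Veronese surface}\label{veronese}

In this section we prove Theorem \ref{t2}. Squaring embeds the plane of binary quadratics in $\PP^4$, with image $V$. Put $X=\PP^4\setminus V$. Barth \cite{Ba70} proved that the complement of a closed complex submanifold of codimension $q$ in a projective space is $q$-convex. By (\ref{ag2}),
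\begin{align}\label{finite}
\dim H^2(X,\cF)<\infty\quad\text{for every coherent sheaf $\cF$ on $X$.}
\end{align}

\subsection{A presentation of the second cohomology group}

Let $\nu:(\PP^1)^4\to\PP^4$ be the finite map that sends $(a_1,\dots,a_4)$ to the quartic with these roots. Put $\tilde X=\nu^{-1}(X)$. A quartic is a square exactly when it has no simple root. Hence $\tilde X$ is covered by the four sets
\begin{align*}
U_i=\{a_i\neq a_j\ \text{for all}\ j\neq i\}.
\end{align*}
Each $U_i$ is Stein, because its complement in $(\PP^1)^4$ is a divisor of positive degree in every factor. Put $U_{ij}=U_i\cap U_j$. Every intersection of three or four of the $U_i$ is the set $U$ of quadruples of distinct points.

Fix a coherent sheaf $\cF$ on $X$, and put $\cG=\nu^*\cF$. The trace makes $\cF$ a direct summand of $\nu_*\cG=\cF\otimes\nu_*\cO$, and $H^i(\tilde X,\cG)=H^i(X,\nu_*\cG)$. It is therefore enough to prove the vanishing for $\cG$. Let $A=\cG(U)$, and define a continuous map of Fr\'echet spaces
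\begin{align*}
T:A^4\oplus\bigoplus_{i<j}\cG(U_{ij})\longrightarrow A^6,\qquad T(b,c)=(b_i-b_j+c_{ij}|_U)_{i<j}.
\end{align*}

\begin{lemma}\label{coker}
We have $H^i(\tilde X,\cG)=0$ for $i\geq3$, and $H^2(\tilde X,\cG)\cong\operatorname{Coker}T$. The range of $T$ is closed.
\end{lemma}

\begin{proof}
Restriction to $U$ maps the alternating \v Cech complex of $\{U_i\}$ to the cochain complex
\begin{align*}
A^4\stackrel{\delta}{\longrightarrow}A^6\longrightarrow A^4\longrightarrow A\longrightarrow0
\end{align*}
of a solid tetrahedron with coefficients in $A$. This complex is exact in positive degrees, and the map is bijective in degrees $2$ and $3$. So $H^3=0$, and the space of \v Cech $2$-cocycles is isomorphic to $A^6/\delta A^4$. Dividing by the \v Cech coboundaries gives $\operatorname{Coker}T$. This cokernel is finite-dimensional by (\ref{finite}), applied to $\nu_*\cG$. Hence the range of $T$ is closed.
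\end{proof}

\subsection{Approximate solution of the Cousin problems}

Let $[ij]$ be the determinant of homogeneous coordinates of $a_i$ and $a_j$. The cross-ratio
\begin{align*}
\lambda=\frac{[12][34]}{[13][24]}=1-\frac{[14][23]}{[13][24]}
\end{align*}
is a holomorphic map $U_{ij}\to\PP^1$ for every $i<j$, and $\lambda(U)\subseteq\PP^1\setminus\{0,1,\infty\}$. On $U_{ij}\setminus U$ the two remaining points coincide, so $\lambda$ takes a constant value $s_{ij}$ there. These values are
\begin{align*}
s_{12}=s_{34}=0,\qquad s_{13}=s_{24}=\infty,\qquad s_{14}=s_{23}=1.
\end{align*}
For $s\in\{0,1,\infty\}$, choose round discs $\Delta_s\ni s$ with pairwise disjoint closures, and put $W_s=U\cap\lambda^{-1}(\Delta_s)$.

\begin{lemma}\label{runge}
Let $s,s'\in\{0,1,\infty\}$ be distinct, and let $g,g'\in A$. There is a sequence in $A$ that converges to $g$ in $\cG(W_s)$ and to $g'$ in $\cG(W_{s'})$.
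\end{lemma}

\begin{proof}
Let $\mu$ be a M\"obius transformation that sends the third of the points $0,1,\infty$ to $\infty$. Then $\mu\circ\lambda$ is a holomorphic function on $U$. By Runge's theorem, there are polynomials $p_m$ that tend uniformly to $1$ on $\mu(\Delta_s)$ and to $0$ on $\mu(\Delta_{s'})$. The sequence $g'+p_m(\mu\circ\lambda)(g-g')$ has the required limits.
\end{proof}

\begin{prop}\label{dense}
The range of $T$ is dense.
\end{prop}

\begin{proof}
Let $f=(f_{ij})\in A^6$. We look for $b\in A^4$ of the form
\begin{align*}
b=\tfrac12(x+y+z,\ x-y-z,\ -x+y-z,\ -x-y+z),\qquad x,y,z\in A.
\end{align*}
The six conditions ``$b_i-b_j=f_{ij}$ on $W_{s_{ij}}$'' become
\begin{align*}
y+z&=f_{12},& y-z&=f_{34}&&\text{on }W_0,\\
x+z&=f_{13},& x-z&=f_{24}&&\text{on }W_\infty,\\
x+y&=f_{14},& x-y&=f_{23}&&\text{on }W_1.
\end{align*}
After a division by $2$, each line prescribes two of the unknowns as restrictions of elements of $A$. Each unknown occurs in only two of the three lines, so Lemma \ref{runge} applies to it. We obtain a sequence $b^m\in A^4$ such that
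\begin{align*}
e_{ij}^m:=f_{ij}-(b_i^m-b_j^m)\longrightarrow0\quad\text{in }\cG(W_{s_{ij}}),\ \text{for all }i<j.
\end{align*}

Fix $i<j$, and put $s=s_{ij}$ and $W=U_{ij}\cap\lambda^{-1}(\Delta_s)$. Then $U_{ij}=U\cup W$ and $U\cap W=W_s$. Since $U_{ij}$ is Stein, the Mayer--Vietoris sequence shows that the sum of restrictions
\begin{align*}
A\oplus\cG(W)\longrightarrow\cG(W_s)
\end{align*}
is surjective. It is therefore open. So we can write $e_{ij}^m=g_{ij}^m+h_{ij}^m$ on $W_s$, where $h_{ij}^m\in\cG(W)$ and $g_{ij}^m\to0$ in $A$. The section $e_{ij}^m-g_{ij}^m$ on $U$ and the section $h_{ij}^m$ on $W$ glue to a section $c_{ij}^m\in\cG(U_{ij})$. It follows that
\begin{align*}
f-T(b^m,c^m)=(g_{ij}^m)_{i<j}\longrightarrow0\quad\text{in }A^6.
\end{align*}
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma \ref{coker} and Proposition \ref{dense}, $T$ is surjective. Thus $X$ is cohomologically $2$-complete.

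A line in $V\cong\PP^2$ is a conic in $\PP^4$. Lefschetz duality therefore gives
\begin{align*}
H^6(X,\Z)\cong H_2(\PP^4,V;\Z)\cong\operatorname{Coker}\big(H_2(V,\Z)\to H_2(\PP^4,\Z)\big)\cong\Z/2.
\end{align*}
For $q\geq2$, the manifold $X\times\PP^{q-2}$ has dimension $q+2$, and by the K\"unneth formula its integral cohomology is nonzero in degree $2q+2$. By Lemma \ref{morse} $(i)$, it is not $q$-complete. By Lemma \ref{proj}, it is $q$-convex and cohomologically $q$-complete. It is quasi-projective, and it is simply connected because $V$ has real codimension $4$. Proposition \ref{raise} $(i)$ preserves all these properties and gives the dimensions $n>q+2$.
\end{proof}

\section{Domains in Euclidean space}

Let $\Sigma$ be the triangulation of the real projective plane with vertices $1,\dots,6$. It has $15$ edges and $10$ triangles. For a face $\sigma$, put
\begin{align*}
U_\sigma=\{z\in\C^6\mid z_i\neq0\ \text{for all}\ i\notin\sigma\},\qquad\Omega=\bigcup_\sigma U_\sigma.
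\end{align*}
Each $U_\sigma$ is Stein. The complement $R=\C^6\setminus\Omega$ is a union of ten coordinate subspaces of dimension $3$.

\begin{lemma}\label{cell}
For every $k\geq1$ and every Stein manifold $S$, the product $\Omega^k\times S$ is cohomologically $(2k+1)$-complete.
\end{lemma}

\begin{proof}
For an open set $W$, let $\C_W$ be the constant sheaf on $W$, extended by zero. If $\tau\subseteq\sigma$, then $U_\tau\subseteq U_\sigma$. The incidence numbers of the cell decomposition dual to $\Sigma$ thus define a complex of sheaves on $\Omega$,
\begin{align}\label{resol}
0\longrightarrow\bigoplus_{|\sigma|=1}\C_{U_\sigma}\longrightarrow\bigoplus_{|\sigma|=2}\C_{U_\sigma}\longrightarrow\bigoplus_{|\sigma|=3}\C_{U_\sigma}\longrightarrow\C_\Omega\longrightarrow0.
\end{align}
Let $z\in\Omega$ and $\tau=\{i\mid z_i=0\}$. If $\tau\neq\emptyset$, the stalk of (\ref{resol}) at $z$ is the augmented chain complex of the closed cell dual to $\tau$. If $\tau=\emptyset$, it is the augmented chain complex of the whole projective plane. Both are exact over $\C$, so (\ref{resol}) is exact.

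Taking external tensor products, we obtain a resolution of length $2k$ of the constant sheaf on $\Omega^k\times S$. Its terms are finite sums of sheaves $\C_W$ with $W$ Stein. In the category of sheaves of vector spaces, $\Ext^i(\C_W,\cF)=H^i(W,\cF)$, and this vanishes when $W$ is Stein, $\cF$ is coherent and $i>0$. Dimension shifting gives $H^i(\Omega^k\times S,\cF)=0$ for $i>2k$.
\end{proof}

\begin{lemma}\label{nine}
$H_9(\Omega,\Z/2)\neq0$.
\end{lemma}

\begin{proof}
For a triangle $\sigma$, consider the compact $9$-dimensional set
\begin{align*}
C_\sigma=\{|z_i|\leq1\ \text{for}\ i\in\sigma,\ \ |z_i|=1\ \text{for}\ i\notin\sigma\}\subseteq\Omega.
\end{align*}
Every edge lies in exactly two triangles, so $\sum_\sigma C_\sigma$ is a cycle modulo $2$. Fix a triangle $\sigma_0$. Since $\sigma_0$ is a maximal face, the set
\begin{align*}
\{z_i=0\ \text{for}\ i\in\sigma_0,\ \ z_i>0\ \text{for}\ i\notin\sigma_0\}
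\end{align*}
is a properly embedded $3$-dimensional submanifold of $\Omega$. It meets the cycle transversally in exactly one point, so the cycle is not a boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
$(i)$ Put $\Omega_r=\C^{6+r}\setminus(R\times\{0\})$. The domain $\Omega_{r+1}$ is the union of $\Omega_r\times\C$ and $\C^{6+r}\times\C^*$, which intersect in $\Omega_r\times\C^*$. Starting from Lemma \ref{cell}, the Mayer--Vietoris sequence shows by induction that $\Omega_r\times S$ is cohomologically $(3+r)$-complete for every Stein manifold $S$. By Alexander duality and Lemma \ref{nine},
\begin{align*}
H_{9+2r}(\Omega_r,\Z/2)\cong H^2_c(R,\Z/2)\cong H_9(\Omega,\Z/2)\neq0.
\end{align*}
So $\Omega_r$ is not $(3+r)$-complete, by Lemma \ref{morse} $(i)$. The required domain is $\Omega_{q-3}\times\C^{n-q-3}$, which contains $\Omega_{q-3}$ as a closed submanifold.

$(ii)$ By Lemma \ref{cell}, $\Omega^k$ is cohomologically $(2k+1)$-complete. By the K\"unneth formula, $H_{9k}(\Omega^k,\Z/2)\neq0$. Lemma \ref{morse} $(i)$ shows that $\Omega^k$ is not $3k$-complete.
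\end{proof}

Corollary \ref{c1} answers the converse problem for manifolds in general. For the narrower class of domains in $\C^n$, our arguments do not decide the degrees $q=2$, $q=n-2$ and $q=n-1$. For $q=2$, a natural candidate is the complement in $\C^5$ of the cone over $V$. The proof of Proposition \ref{dense} applies to it, but (\ref{finite}) is no longer available, and we do not know whether the corresponding map $T$ has closed range.

\end{document}
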